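\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\sO}{\mathcal{O}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\NE}{\overline{NE}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[LMMP for $F$-regular varieties]{On the log minimal model program for $F$-regular varieties of any dimension over imperfect fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

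\begin{abstract}
We prove the cone, contraction and base point free theorems, the existence and termination of flips, and the existence of log minimal models for varieties which are globally $F$-regular over their base, or have a finite cover which is. The dimension, the characteristic $p>0$ and the $F$-finite ground field are arbitrary, and resolution of singularities is not assumed. In particular, $\bQ$-factorial globally $F$-regular projective varieties are Mori dream spaces. We also show that the algebra of any divisor on a strongly $F$-regular singularity is finitely generated, with a sharp degree bound in terms of the $F$-signature.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Das and Waldron \cite{DW22}, building on \cite{HX15,CTX15,Bir16,BW17}, established the log minimal model program (LMMP) for threefolds over $F$-finite fields of characteristic $p>5$: the cone theorem, birational contractions, flips and log minimal models. The threefold theory has since been extended to characteristic $5$ over perfect fields \cite{HW22}, to excellent bases \cite{BMP23}, and to Mori fiber spaces over arbitrary fields \cite{Wal23}. The partial results in dimension four, such as \cite{HW23,Wal26}, assume resolution of singularities.

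The construction of threefold flips in \cite{HX15,DW22} has three parts. One reduces to pl-flips with standard coefficients, one shows that for $p>5$ these are $F$-regular over the base, and one deduces finite generation from $F$-regularity. The last part relies on resolutions and on the geometry of surfaces. In this article we show that $F$-regularity by itself implies finite generation, for all divisors and in every dimension and characteristic. This gives the whole LMMP for the following class of varieties.

Throughout, $k$ is an $F$-finite field of characteristic $p>0$, and $f:X\to Z$ is a projective morphism of quasi-projective $k$-varieties, with $X$ normal.

\begin{definition}
We say that $X$ is \emph{$F$-regularly covered over $Z$} if $Z$ is covered by affine open sets $V$ for which there is a finite surjective morphism $Y\to f^{-1}(V)$ with $Y$ globally $F$-regular.
\end{definition}

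The main example is a variety which is globally $F$-regular over $Z$. The definition also admits all wild and inseparable quotients of these, which need not be $F$-pure. We begin with the cone and contraction theorems. The integer $d_C$ is the correction term of \cite{DW22}, recalled in Section \ref{sec:prelim}.

\begin{theorem}\label{thm:cone}
Let $X$ be $F$-regularly covered over $Z$. Then there are finitely many curves $C_i$ contracted by $f$ such that:
\begin{enumerate}
\item $\NE(X/Z)=\sum_i\bR_{\geq0}[C_i]$.
\item Every face of $\NE(X/Z)$ is contracted by a projective morphism over $Z$.
\item If $(X,B)$ is an $F$-pure pair with $\bQ$-boundary, then every $(K_X+B)$-negative extremal ray contains a curve $C$ with
\[0<-(K_X+B)\cdot_kC\leq(\dim X+1)\,d_C.\]
\end{enumerate}
\end{theorem}

Flips exist, and they can be described explicitly.

\begin{theorem}\label{thm:flip}
Let $(X,B)$ be a $\bQ$-factorial dlt pair and $f:X\to Z$ a $(K_X+B)$-flipping contraction. Suppose that $X$ is $F$-regularly covered over $Z$, which holds for instance if $Z$ is strongly $F$-regular. Then the flip of $f$ exists.

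Suppose moreover that $\sO_{Z,z}$ is strongly $F$-regular with $F$-signature $s$, and put $m=\operatorname{lcm}(1,\dots,\lfloor1/s\rfloor)$. Then over $\Spec\sO_{Z,z}$ the flip is the normalized blowup of $\sO_Z(mf_*D)$, for any Weil divisor $D$ which is negative on the flipping curves.
\end{theorem}

\begin{theorem}\label{thm:bpf}
Let $X$ be $F$-regularly covered over $Z$. Then every $f$-nef $\bR$-Cartier divisor is $f$-semi-ample.
\end{theorem}

\begin{theorem}\label{thm:lmm}
Let $X$ be $F$-regularly covered over $Z$. Then $X$ has a small projective $\bQ$-factorialization $X'$. For every $\bR$-divisor $D$ on $X'$ we can run the $D$-MMP over $Z$. Any choice of steps terminates, either with a model on which $D$ is semi-ample over $Z$ or with a Mori fiber space.

In particular, every klt pair $(X,B)$ has a good log minimal model or a Mori fiber space over $Z$.
\end{theorem}

These results rest on the next one.

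\begin{theorem}\label{thm:fg}
Let $X$ be $F$-regularly covered over $Z$, and let $D_1,\dots,D_r$ be Weil divisors on $X$. Then
\[\bigoplus_{m\in\bN^r}f_*\sO_X(m_1D_1+\dots+m_rD_r)\]
is a finitely generated $\sO_Z$-algebra.
\end{theorem}

The proof does not use induction on the dimension. If $R$ is the ring in question, $F$-regularity provides a free summand of $R^{1/q}$ which accounts for a fixed proportion of its rank. The translates of this summand by many fractional powers of an element $x$ must therefore be linearly dependent. The resulting vanishing determinant is an equation of integral dependence for $x$ over elements of smaller degree.

\begin{remark}
One would like to have flips and log minimal models for every klt pair in every dimension, and we do not prove this. Klt threefolds need not be $F$-regular \cite{CTW18}, so our theorems do not contain those of \cite{DW22} as stated. They do contain the case from which the flips of \cite{DW22} are derived, namely \cite[Theorem 6.4]{DW22}: this is part (2) of the next corollary with $\dim X=3$ and $W=\lfloor B\rfloor$.
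\end{remark}

Our first application has no $F$-singularities in its hypotheses. For a log canonical center $W$ of a dlt pair, we write $W^\nu$ for its normalization and $B_W$ for the different on $W^\nu$.

\begin{corollary}\label{cor:dlt}
Let $(X,B)$ be a dlt pair of any dimension with $\bQ$-boundary, and $f:X\to Z$ a contraction such that $-(K_X+B)$ is $f$-ample. Let $W$ be a log canonical center, and assume that either
\begin{enumerate}
\item $W$ is a point, or
\item $p>5$, the pair $(W^\nu,B_W)$ is klt with standard coefficients, and either $\dim W=1$ or $\dim W=\dim f(W)=2$.
\end{enumerate}
Then Theorems \ref{thm:cone}--\ref{thm:fg} apply over a neighborhood of $f(W)$. In particular, if $f$ is a flipping contraction then its flip exists there.
\end{corollary}

Globally $F$-regular projective varieties are of Fano type \cite{SS10}, and they were recently shown to be rationally chain connected \cite{JLR26}. We obtain another property expected from the analogy with characteristic zero.

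\begin{corollary}\label{cor:mds}
A $\bQ$-factorial globally $F$-regular projective variety is a Mori dream space.
\end{corollary}

The last result is a counterpart in every dimension of \cite[Corollary 1.12]{DW22}, which Aberbach and Polstra applied to tight closure in dimension four \cite{AP22}.

\begin{theorem}\label{thm:local}
Let $A$ be an $F$-finite strongly $F$-regular Noetherian local ring with $F$-signature $s$, and let $D$ be a Weil divisor on $\Spec A$. Then $\bigoplus_{m\geq0}A(mD)$ is a finite module over the subalgebra generated in degrees at most $1/s$. In particular it is a finitely generated $A$-algebra.
\end{theorem}

The bound is sharp, see Remark \ref{rem:sharp}. For torsion divisors it recovers Carvajal-Rojas' bound $1/s$ on their order \cite{CR22}. To our knowledge, finite generation was open in dimension at least four, even for $D=-K_A$.

\subsection{Organization of the paper}
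Section \ref{sec:prelim} fixes notation. Section \ref{sec:integral} contains the determinant argument and the proof of Theorem \ref{thm:local}. Theorem \ref{thm:fg} is proved in Section \ref{sec:fg}. We deduce Theorems \ref{thm:cone} and \ref{thm:bpf} in Section \ref{sec:cone}, Theorems \ref{thm:flip} and \ref{thm:lmm} in Section \ref{sec:flips}, and the corollaries in Section \ref{sec:cor}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Varieties}
Varieties are integral, but need not be geometrically integral. We use \cite{Kol13} for the terminology of pairs, and $\bN$ contains $0$. A \emph{contraction} is a projective morphism $g:X\to Y$ with $g_*\sO_X=\sO_Y$. An open subset is \emph{big} if its complement has codimension at least two.

Let $C\subseteq X$ be a proper curve, and $\overline C$ an irreducible component of $C\otimes_k\overline k$ with its reduced structure. By \cite[Lemma 4.1]{DW22} there is a positive integer $d_C$ such that
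\[L\cdot_kC=d_C\,(L_{\overline k}\cdot_{\overline k}\overline C)\]
for every Cartier divisor $L$.

\subsection{Frobenius}
The letter $q$ always denotes a power $p^e$. We recall from \cite{Kun76} that $F$-finite Noetherian rings are excellent, and that an $F$-finite Noetherian local domain $A$ with fraction field $K$ and residue field $\kappa$ satisfies
\begin{equation}\label{eq:kunz}
[K^{1/q}:K]=[\kappa^{1/q}:\kappa]\,q^{\dim A}.
\end{equation}

Let $X$ be a normal integral $F$-finite Noetherian scheme with function field $K$. We regard $\sO_X(E)$ as a subsheaf of $K$, and identify $F^e_*\sO_X(E)$ with $\sO_X(E)^{1/q}\subseteq K^{1/q}$. An $\sO_X$-linear map $\theta:\sO_X(E)^{1/q}\to\sO_X$ extends to a $K$-linear map $K^{1/q}\to K$. For every Weil divisor $D$ it satisfies
\begin{equation}\label{eq:twist}
\theta\big(\sO_X(E+qD)^{1/q}\big)\subseteq\sO_X(D),
\end{equation}
as one checks at the points of codimension one, where $D$ is principal. If $X$ is a variety, duality for Frobenius gives
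\begin{equation}\label{eq:dual}
\mathcal{H}om\big(\sO_X(E)^{1/q},\sO_X\big)\cong\sO_X\big((1-q)K_X-E\big)^{1/q}.
\end{equation}

\subsection{$F$-singularities}
\begin{definition}[{\cite{SS10}}]
Let $B\geq0$ be a $\bQ$-divisor on $X$. Then $(X,B)$ is \emph{globally $F$-regular} if for every effective Weil divisor $G$ the inclusion
\[\sO_X\to\sO_X\big(\lceil(q-1)B\rceil+G\big)^{1/q}\]
splits for some $q$. It is \emph{globally $F$-regular over $Z$} if this holds over each member of an affine open cover of $Z$, and \emph{strongly $F$-regular} if it holds locally on $X$. We omit $B$ when it is zero.

The pair is \emph{$F$-pure} if at each point of $X$ the inclusion $\sO_X\to\sO_X(\lfloor(q-1)B\rfloor)^{1/q}$ splits for infinitely many $q$.
\end{definition}

In the definition of global $F$-regularity, $q$ may be taken arbitrarily large \cite[Proposition 3.8]{SS10}. The property passes to open subsets. It also passes from a big open subset to the whole variety, because the sheaves involved are reflexive.

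For a local domain $A$ as in \eqref{eq:kunz}, let $a_q$ be the largest rank of a free direct summand of $A^{1/q}$. The \emph{$F$-signature} $s=\lim a_q/[K^{1/q}:K]\leq1$ exists by \cite{Tuc12}, and it is positive when $A$ is strongly $F$-regular by \cite{AL03}.

\begin{lemma}\label{lem:stable}
Let $X$ be $F$-regularly covered over $Z$. Let $X\dashrightarrow X'$ be a birational map over $Z$ to a normal variety projective over $Z$, whose inverse contracts no divisor. Then $X'$ is $F$-regularly covered over $Z$, and also over $X'$ itself.
\end{lemma}

\begin{proof}
We may assume that $Z$ is affine and that $Y\to X$ is a finite globally $F$-regular cover. Let $Y'$ be the normalization of $X'$ in $K(Y)$. A big open subset of $X'$ is isomorphic to an open subset of $X$, so a big open subset of $Y'$ is isomorphic to an open subset of $Y$. Hence $Y'$ and all of its open subsets are globally $F$-regular.
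\end{proof}

\section{Integral dependence}\label{sec:integral}

Everything in this article depends on the following piece of linear algebra.

\begin{lemma}\label{lem:det}
Let $K$ be an $F$-finite field. Let $b_1,\dots,b_a\in K^{1/q}$, and let $\phi_1,\dots,\phi_a:K^{1/q}\to K$ be $K$-linear maps with $\phi_\alpha(b_\beta)=\delta_{\alpha\beta}$. Let $x\in K^*$, and let $t_0,\dots,t_{N-1}$ be integers, where
\[Na>[K^{1/q}:K].\]
For $0\leq i,j<N$ consider the $a\times a$ matrix
\[M_{ij}=\Big(\phi_\alpha\big(x^{(t_j-t_i)/q}\,b_\beta\big)\Big)_{\alpha,\beta}.\]
Let $T$ be a non-zero element, and $S$ a subring, of an extension field of $K$. Suppose that $S$ contains the entries of $T^{j-i}M_{ij}$ for $i<j$ and the entries of $xT^{N+j-i}M_{ij}$ for $i>j$. Then $xT^N$ is integral over $S$.
\end{lemma}

\begin{proof}
The block matrix $(M_{ij})$ is obtained by evaluating the $Na$ linear forms $u\mapsto\phi_\alpha(x^{-t_i/q}u)$ on the $Na$ vectors $x^{t_j/q}b_\beta$ of $K^{1/q}$. These vectors are linearly dependent over $K$, so the matrix is singular. Hence so is its conjugate $(T^{j-i}M_{ij})$.

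The diagonal blocks are identity matrices. So we can write
\[(T^{j-i}M_{ij})=I+U+(xT^N)^{-1}L,\]
where $U$ is strictly upper triangular, and $U$ and $L$ have entries in $S$. The polynomial $\det(I+U+zL)\in S[z]$ has constant term $\det(I+U)=1$, and it vanishes at $z=(xT^N)^{-1}$. Multiplying by $(xT^N)^{Na}$ gives a monic equation for $xT^N$ over $S$.
\end{proof}

This gives a criterion for a graded ring to be Noetherian which involves a single value of $q$. We give $R^{1/q}$ its natural $\frac1q\bN$-grading.

\begin{proposition}\label{prop:criterion}
Let $R=\bigoplus_{n\geq0}R_n$ be a graded domain such that $R_0$ is $F$-finite and Noetherian, each $R_n$ is a finite $R_0$-module, and $L=\Frac R$ is a finitely generated extension of $\Frac R_0$. Suppose that for some $q$ there are homogeneous elements $b_1,\dots,b_a\in R^{1/q}$ and homogeneous $R$-linear maps $\phi_1,\dots,\phi_a:R^{1/q}\to R$ such that
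\[\phi_\alpha(b_\beta)=\delta_{\alpha\beta}\qquad\text{and}\qquad qa>[L^{1/q}:L].\]
Then $R$ is a finitely generated $R_0$-algebra.
\end{proposition}

\begin{proof}
Put $\delta=\max_\beta\deg b_\beta$, and note that $\phi_\alpha$ has degree $-\deg b_\alpha\leq0$. Let $x\neq0$ be homogeneous of degree $n>q\delta$, and let $S$ be the subring generated by the homogeneous elements of degree less than $n$. For $0<t<q$ the element $\phi_\alpha(x^{t/q}b_\beta)\in R$ is homogeneous of degree at most
\[n-\frac nq+\delta<n,\]
so it lies in $S$.

Apply Lemma \ref{lem:det} to the field $L$, with $N=q$, $t_i=i$ and $T=1$. For $i<j$ the entries of $M_{ij}$ have the form above with $t=j-i$. For $i>j$ the entries of $xM_{ij}$ have that form with $t=q+j-i$. Therefore $x$ is integral over $S$.

By induction on the degree, $R$ is integral over the finitely generated $R_0$-algebra $R'$ generated in degrees at most $q\delta$. The extension $L/\Frac R'$ is algebraic and finitely generated, hence finite. As $R'$ is excellent, its integral closure in $L$ is a finite $R'$-module. So is the submodule $R$.
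\end{proof}

In the local case a better choice of the exponents $t_i$ gives the sharp bound.

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $\fm$, $\kappa$ and $K$ be the maximal ideal, residue field and fraction field of $A$, and put $r_q=[K^{1/q}:K]$. Write $R=\bigoplus_{l\geq0}A(lD)T^l\subseteq K[T]$. Fix an integer $m>1/s$ and a non-zero $x\in A(mD)$. We will show that $xT^m$ is integral over the subalgebra $S$ generated in degrees less than $m$. The theorem then follows as in the last paragraph of the previous proof.

\emph{Step 1:} A large free summand.

Choose $0\neq c\in A$ with $\dv c\geq mD$ and $\dv c\geq-mD$. Let $\pi:A^{1/q}\to A^{\oplus a_q}$ be a surjection. The image of $c^{1/q}A^{1/q}$ in $\kappa^{\oplus a_q}$ has codimension at most
\[\ell_A\big(A^{1/q}/(\fm A^{1/q}+c^{1/q}A^{1/q})\big)=[\kappa^{1/q}:\kappa]\,\ell_A\big(A/(\fm^{[q]}+cA)\big)=O(r_q/q).\]
Here we used \eqref{eq:kunz} and $\dim A/cA<\dim A$. So the dimension $a$ of this image satisfies $a/r_q\to s$, and we can fix $q$ with $ma>r_q$.

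Choose $b_1,\dots,b_a\in c^{1/q}A^{1/q}$ with independent images in $\kappa^{\oplus a_q}$. The $\pi(b_\beta)$ are part of a basis of $A^{\oplus a_q}$. Hence there are $A$-linear maps $\phi_\alpha:A^{1/q}\to A$ with $\phi_\alpha(b_\beta)=\delta_{\alpha\beta}$.

\emph{Step 2:} The determinant.

Put $N=m$ and $t_i=\lfloor iq/m\rfloor$ for $0\leq i<m$. Given $i\neq j$, set
\[(t,l)=\begin{cases}(t_j-t_i,\ j-i)&\text{if }i<j,\\(q+t_j-t_i,\ m+j-i)&\text{if }i>j.\end{cases}\]
Then $t\geq0$, $0<l<m$ and $|lq-tm|<m$. Consequently
\[\dv(x^tc)+lqD=t(\dv x+mD)+\dv c+(lq-tm)D\geq0.\]
So $x^{t/q}b_\beta\in A(lqD)^{1/q}$, and \eqref{eq:twist} gives
\[\phi_\alpha(x^{t/q}b_\beta)\,T^l\in A(lD)T^l\subseteq S.\]
These are exactly the entries which appear in Lemma \ref{lem:det}. Hence $xT^m$ is integral over $S$.
\end{proof}

\begin{remark}\label{rem:sharp}
Let $A$ be the $m$-th Veronese subring of $k[[u,v]]$. It has $F$-signature $1/m$, and its class group is generated by a divisor $D$ of order $m$. Write $A(mD)=Ax$. The fractional ideals $A(lD)$ with $0<l<m$ are not invertible, so a product of them of total degree $im>0$ lies in $\fm x^i$. Thus $xT^m$ is not integral over the elements of smaller degree, and the bound $1/s$ cannot be lowered.
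\end{remark}

\section{Finite generation}\label{sec:fg}

To apply Proposition \ref{prop:criterion} we need many free summands over a ring which is not yet known to be Noetherian. Steps 1--3 below adapt known arguments to this situation. Step 1 follows Hochster and Huneke \cite[Section 6]{HH90}, Step 2 is the $F$-regularity of section rings as in \cite{Has03,SS10}, and Step 3 follows the proof of positivity of the $F$-signature in \cite{PT18}.

\begin{proof}[Proof of Theorem \ref{thm:fg}]
The statement is local on $Z$, so we assume that $Z$ is affine and that there is a finite surjection $\pi:Y\to X$ with $Y$ globally $F$-regular. Put $K=K(X)$ and $D_m=\sum m_iD_i$, and let
\[R=R(X;D_1,\dots,D_r)=\bigoplus_{m\in\bN^r}H^0(X,\sO_X(D_m))\,T^m\subseteq K[T_1,\dots,T_r].\]
In this proof ``homogeneous'' refers to the grading by $\bN^r$.

\emph{Step 0:} We may assume that $X$ is globally $F$-regular and that $D_1$ is an ample Cartier divisor.

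Let $u\in H^0(Y,\sO_Y(\pi^*D_m))$. The $j$-th coefficient of its characteristic polynomial over $K$ lies in $H^0(X,\sO_X(jD_m))$, as one sees in codimension one. Hence $R(Y;\pi^*D_1,\dots,\pi^*D_r)$ is integral over $R$. By the Artin--Tate lemma it suffices to prove that the larger ring is finitely generated (compare \cite{Oka16}). We may also add an ample divisor to the list, because the original ring is a quotient of the new one.

Since $D_1$ is ample, $L=\Frac R$ is equal to $K(T_1,\dots,T_r)$. This field is $F$-finite and is generated by homogeneous elements of $R$, so it has a $p$-basis $y_1,\dots,y_d$ consisting of such elements. For every $q$, the monomials $y^{\alpha/q}$ with $0\leq\alpha_i<q$ form a basis of $L^{1/q}$ over $L$. Let $\lambda_{q,\alpha}:L^{1/q}\to L$ be the dual basis, and write $R[y^{1/q}]=\bigoplus_\alpha Ry^{\alpha/q}$.

\emph{Step 1:} There is a homogeneous $0\neq c\in R$ with $cR^{1/q}\subseteq R[y^{1/q}]$ for all $q$.

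Cover the regular locus of $X$ by finitely many affine open sets $U_j$ on which all the $D_i$ are principal. The ring $A_j=R(U_j;D_1,\dots,D_r)$ is a polynomial ring over $\sO_X(U_j)$, so $A_j^{1/p}$ is a finite $A_j$-module. Since $X$ is normal, $R=\bigcap_jA_j$.

Choose finitely many generators of each $A_j^{1/p}$. Choose $0\neq c_1\in R$ which multiplies into $R$ all values of the $\lambda_{p,\alpha}$ on these generators. Then $c_1\lambda_{p,\alpha}(A_j^{1/p})\subseteq A_j$ for every $j$, and therefore $c_1\lambda_{p,\alpha}(R^{1/p})\subseteq R$. In other words, $c_1$ annihilates the graded module $R^{1/p}/R[y^{1/p}]$. The annihilator is a homogeneous ideal, so we may take $c_1$ to be homogeneous.

Put $c=c_1^2$, and suppose inductively that $cR^{1/q}\subseteq R[y^{1/q}]$. Taking $p$-th roots, and using that $c^{1/p}$ divides $c_1$ in $R^{1/p}$, we get
\[c_1R^{1/pq}\subseteq R^{1/p}[y^{1/pq}].\]
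Multiplying by $c_1$ once more gives $cR^{1/pq}\subseteq R[y^{1/pq}]$.

\emph{Step 2:} For some power $q_0>1$ of $p$ there is a homogeneous $R$-linear map $\psi:R^{1/q_0}\to R$ with $\psi(c^{1/q_0})=1$.

Write $c=uT^m$, so that $\dv u+D_m\geq0$. Apply global $F$-regularity to this divisor. We obtain $q_0>\max\{1,m_1,\dots,m_r\}$ and a map $\theta:\sO_X(D_m)^{1/q_0}\to\sO_X$ with $\theta(u^{1/q_0})=1$. For a homogeneous element $wT^n$ of $R$ define
\[\psi\big((wT^n)^{1/q_0}\big)=\begin{cases}\theta(w^{1/q_0})\,T^l&\text{if }n=m+q_0l\text{ with }l\in\mathbb Z^r,\\0&\text{otherwise.}\end{cases}\]
In the first case $l\in\bN^r$ because $m_i<q_0$, and $\theta(w^{1/q_0})\in H^0(X,\sO_X(D_l))$ by \eqref{eq:twist}. So $\psi$ takes values in $R$. It is $R$-linear because $\theta$ is $K$-linear.

\emph{Step 3:} Conclusion.

Put $q=q_0^d$ and $Q=qq_0$. For each of the $q^d$ multi-indices $\alpha$ with $0\leq\alpha_i<q$, set
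\[b_\alpha=y^{\alpha/Q}\in R^{1/Q},\qquad\phi_\alpha(v)=\psi\Big(\big(c\,\lambda_{q,\alpha}(v^{q_0})\big)^{1/q_0}\Big)\quad\text{for }v\in R^{1/Q}.\]
By Step 1 we have $c\,\lambda_{q,\alpha}(v^{q_0})\in R$, so $\phi_\alpha$ is a homogeneous $R$-linear map $R^{1/Q}\to R$. By Step 2, $\phi_\alpha(b_\beta)=\delta_{\alpha\beta}$. Finally
\[Q\cdot q^d>q_0^dq^d=[L^{1/Q}:L].\]
Grade $R$ by total degree. Its graded pieces are finite $\sO_Z(Z)$-modules because $f$ is projective. So Proposition \ref{prop:criterion} shows that $R$ is finitely generated.
\end{proof}

\section{Cone and base point free theorems}\label{sec:cone}

The passage from finite generation to the LMMP is due to Hu and Keel \cite{HK00} and to Corti and Lazi\'c \cite{CL13}. We give the arguments in this section and the next, since we need them over a base and over an imperfect field.

\subsection{Base point free theorem}

\begin{lemma}\label{lem:bpf}
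Let $X$ be $F$-regularly covered over $Z$. Then every $f$-nef Cartier divisor $D$ is $f$-semi-ample.
\end{lemma}

\begin{proof}
We may assume that $Z$ is affine. Let $A$ be an ample Cartier divisor. By Theorem \ref{thm:fg}, the ring $R(X;D,A)$ is generated over its part of degree zero by finitely many sections $s_i$ of non-zero bidegrees $(a_i,b_i)$. Fix an integer $l>\max a_i$ and a point $x\in X$.

As $lD+A$ is ample, some monomial in the $s_i$ of bidegree $(jl,j)$, with $j>0$, does not vanish at $x$. One of its factors satisfies $a_i\geq lb_i$, and hence $b_i=0$. So the generators with $b_i=0$ have no common zero, and a multiple of $D$ is base point free.
\end{proof}

\subsection{Cone theorem}

\begin{proof}[Proof of Theorem \ref{thm:cone}(1), (2) and Theorem \ref{thm:bpf}]
Choose Cartier divisors $D_1,\dots,D_r$ whose classes span $N^1(X/Z)_\bR$ as a cone. Cover $Z$ by finitely many affine open sets $V$, and choose finitely many homogeneous generators of each $R(f^{-1}(V);D_1,\dots,D_r)$. For $x\in f^{-1}(V)$, let $\Sigma_{V,x}\subseteq N^1(X/Z)_\bR$ be the cone spanned by the classes $[D_m]$, where $m$ runs over the degrees of the generators which do not vanish at $x$. These cones are rational polyhedral, and only finitely many distinct ones occur.

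We claim that their intersection is the nef cone. If $D_m$ is $f$-ample, then some monomial in the generators, of degree a positive multiple of $m$, does not vanish at $x$. So $\Sigma_{V,x}$ contains all rational ample classes, and hence the nef cone. Conversely, let $C$ be a curve contracted to a point of $V$, and let $x\in C$. Then every class in $\Sigma_{V,x}$ is non-negative on $C$. This proves the claim.

Thus the nef cone and its dual $\NE(X/Z)$ are rational polyhedral. Every face of $\NE(X/Z)$ is cut out by a nef Cartier divisor, and Lemma \ref{lem:bpf} provides its contraction. The divisor cutting out an extremal ray is not ample, so the corresponding contraction contracts a curve, which spans the ray. This proves (1) and (2).

Finally, in a real vector space spanned by finitely many Cartier divisors, the $f$-nef divisors form a rational polyhedral cone. So an $f$-nef $\bR$-Cartier divisor is a non-negative combination of $f$-nef Cartier divisors, and Theorem \ref{thm:bpf} follows from Lemma \ref{lem:bpf}.
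\end{proof}

\subsection{Length of extremal rays}
We use the following two results.

\begin{theorem}[{\cite[Theorem 1.1]{Tan18}}]\label{thm:tanaka}
Let $V$ be a normal variety over a field $k$ which is algebraically closed in $K(V)$. Let $V'$ be the normalization of $(V\otimes_k\overline k)_{\mathrm{red}}$. Then the pullback of $K_V$ is linearly equivalent to $K_{V'}+E$ for some $E\geq0$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{JLR25}}]\label{thm:bb}
Let $V'$ be a projective variety over an algebraically closed field, and $H$ a nef $\bR$-Cartier divisor. Let $\gamma$ be a curve in the smooth locus with $K_{V'}\cdot\gamma<0$. Then $V'$ contains a rational curve $\Gamma$ with
\[H\cdot\Gamma\leq(\dim V'+1)\frac{H\cdot\gamma}{-K_{V'}\cdot\gamma}.\]
\end{theorem}

We will make a component of a fiber into a center of $F$-purity, in the manner of \cite{CTX15}, and apply Schwede's $F$-adjunction \cite{Sch09}.

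\begin{proof}[Proof of Theorem \ref{thm:cone}(3)]
Put $N=K_X+B$, and choose $m>0$ such that $mN$ is Cartier. Let $g:X\to Y$ be the contraction of the ray. Let $V$ be a positive-dimensional component of a closed fiber $g^{-1}(y)$, with ideal $I_V$ and generic point $\eta$. We replace $Y$ by an affine neighborhood of $y$, and choose $l$ with $\fm_\eta^l\subseteq\fm_y\sO_{X,\eta}$.

Let $\mathfrak c\subseteq\sO_V$ be the conductor of $V^\nu\to V$. Choose a Cartier divisor $G$ such that $I_V(G)$, $\mathfrak c(G)$ and the sheaves $\sO_X(\lceil rN\rceil+G)$ for $0\leq r<m$ are globally generated.

Let $q$ be one of the infinitely many powers of $p$ given by $F$-purity at $\eta$. Write $q-1=am-r$ with $0\leq r<m$. Then
\[(1-q)K_X-\lfloor(q-1)B\rfloor=\lceil rN\rceil-amN.\]
So by \eqref{eq:dual} there is a map $\sO_X(\lceil rN\rceil-amN)^{1/q}\to\sO_X$ which is surjective at $\eta$. By the choice of $G$, there is also such a map with source $\sO_X(-amN-G)^{1/q}$.

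Precompose this map with multiplication by $q$-th roots of elements of $\fm_y$, as many times as possible while keeping it surjective at $\eta$. This process stops, because a long enough product lies in $\fm_\eta^{[q]}$. Then do the same with sections of $I_V(G)$, say $\mu$ times. We have $\mu<l$, since otherwise the first process could have been continued. The result is a map
\[\phi:\sO_X(M)^{1/q}\to\sO_X,\qquad M=-amN-(\mu+1)G,\]
which is surjective at $\eta$ and sends $I_V(M)^{1/q}$ into $I_V$.

So $\phi$ induces a non-zero map $\sO_V(M)^{1/q}\to\sO_V$. Precomposing with the $q$-th root of a non-zero section of $\mathfrak c(G)$ gives a non-zero map $\sO_{V^\nu}(M-G)^{1/q}\to\sO_{V^\nu}$. By \eqref{eq:dual}, the divisor
\[(1-q)K_{V^\nu}+\big(amN+(\mu+2)G\big)|_{V^\nu}\]
is linearly equivalent to an effective one.

Form $V'$ as in Theorem \ref{thm:tanaka}, viewing $V^\nu$ as a variety over $H^0(V^\nu,\sO_{V^\nu})$. Let $\gamma\subseteq V'$ be a general complete intersection curve. Pull the divisor above back to $V'$, intersect it with $\gamma$, divide by $q-1$ and let $q\to\infty$. Since $\mu<l$, we obtain
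\[K_{V'}\cdot\gamma\leq N\cdot\gamma<0.\]
Theorem \ref{thm:bb} with $H=-N|_{V'}$ gives a rational curve $\Gamma$ with $-N\cdot\Gamma\leq\dim V+1$. Its image $C\subseteq X$ spans the ray, and $-N\cdot_kC\leq d_C(-N\cdot\Gamma)$ by the projection formula.
\end{proof}

\section{Existence of flips and log minimal models}\label{sec:flips}

Let $D$ be a Weil divisor on a normal variety $Y$ such that $\bigoplus_{l\geq0}\sO_Y(lD)$ is finitely generated. Recall from \cite[Lemma 6.2]{KM98} that its $\Proj$ is a normal small modification of $Y$, on which the transform of $D$ is $\bQ$-Cartier and ample over $Y$.

\begin{proof}[Proof of Theorem \ref{thm:flip}]
Since $f$ is small, $X$ and $Z$ have isomorphic big open subsets. So if $Z$ is strongly $F$-regular, then $X$ is globally $F$-regular over $Z$.

Let $D$ be a Weil divisor which is negative on the flipping curves. By Theorem \ref{thm:fg} the algebra
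\[R=\bigoplus_{l\geq0}f_*\sO_X(lD)=\bigoplus_{l\geq0}\sO_Z(lf_*D)\]
is finitely generated. As $\rho(X/Z)=1$, we have $K_X+B\equiv_ZtD$ for some $t>0$. Theorem \ref{thm:bpf} then gives $K_X+B\sim_{\bR,Z}tD$. Therefore $\Proj R$ is the flip.

For the second statement, localize at $z$. By Theorem \ref{thm:local}, $R$ is finite over the subalgebra generated in degrees at most $1/s$. Every homogeneous element of positive degree at most $1/s$ has a power in $R_m$, so $R$ is finite over $\sO_{Z,z}[R_m]$. Hence the normal scheme $\Proj R$ is finite and birational over the blowup of $R_m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lmm}]
By Stein factorization we may assume that $f$ is a contraction.

\emph{Step 1:} Small $\bQ$-factorializations exist.

Put $X_0=X$. Suppose that $X_j$ carries a Weil divisor which is not $\bQ$-Cartier. By Lemma \ref{lem:stable}, Theorem \ref{thm:fg} applies to the identity of $X_j$, and it gives a small projective morphism $X_{j+1}\to X_j$ which is not an isomorphism. Thus $\rho(X_j/X)\geq j$, and it suffices to bound this number.

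Let $Y\to X$ be a projective alteration with $Y$ regular \cite{dJ96}. Let $Y_j\to Y$ be a projective birational morphism from a normal variety which also maps to $X_j$ over $X$. For a $\bQ$-Cartier divisor $L$ on $X_j$, let $L_Y$ be the pushforward to $Y$ of its pullback to $Y_j$.

Suppose that $L_Y\equiv_X0$. Then the pullback of $L$ is numerically equivalent over $X$ to a $\bQ$-Cartier divisor $E$ which is exceptional over $Y$. The image of $E$ has codimension at least two in $X$, hence also in $X_j$, and $E\equiv_{X_j}0$. The negativity lemma \cite[Section 2.4]{DW22}, applied to the Stein factorization of $Y_j\to X_j$, gives $E=0$. So $L\equiv_X0$, and therefore $\rho(X_j/X)\leq\rho(Y/X)$.

From now on $X$ is $\bQ$-factorial.

\emph{Step 2:} The steps of the $D$-MMP exist.

If $D$ is $f$-nef, it is $f$-semi-ample by Theorem \ref{thm:bpf}. Otherwise Theorem \ref{thm:cone} gives the contraction $g:X\to Y$ of a $D$-negative extremal ray. If $\dim Y<\dim X$ this is a Mori fiber space, so assume that $g$ is birational.

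Let $A$ be an ample divisor on $Y$, and $L$ a $\bQ$-divisor on $X$ which is trivial on the ray. Since $\NE(X/Z)$ is polyhedral, for $l\gg0$ the divisor $L+lg^*A$ is nef over $Z$ and cuts out the same ray. It is semi-ample and defines $g$, so $L\sim_{\bQ,Y}0$.

If $g$ is small, its flip exists by Lemma \ref{lem:stable} and Theorem \ref{thm:fg} applied to the identity of $Y$. The descent property just proved is what is needed in \cite[Propositions 3.36 and 3.37]{KM98}. So the next model is again $\bQ$-factorial, and its Picard number over $Z$ is one less after a divisorial contraction and unchanged after a flip. It is $F$-regularly covered over $Z$ by Lemma \ref{lem:stable}, so we can continue.

\emph{Step 3:} Termination.

It remains to exclude an infinite sequence of $D$-flips $X=X_0\dashrightarrow X_1\dashrightarrow\cdots$. Choose divisors $D_1,\dots,D_r$, affine open sets $V\subseteq Z$, and generators of the rings $R_V=R(f^{-1}(V);D_1,\dots,D_r)$ as in the proof of Theorem \ref{thm:cone}(1).

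Take an ample divisor on $X_j$. A positive multiple of its transform on $X$ is numerically equivalent over $Z$ to some $D_m$, and by Lemma \ref{lem:bpf} the two are $\bQ$-linearly equivalent over $Z$. So the transform of $D_m$ on $X_j$ is ample over $Z$, and over $V$ we have $X_j=\Proj\bigoplus_{l\geq0}(R_V)_{lm}$.

This scheme is covered by the spectra of the rings $R_V[1/u]_0\subseteq K(X)$, where $u$ runs over the monomials in the generators whose degree is a positive multiple of $m$. Such a ring depends only on which generators occur in $u$. Hence only finitely many models of $K(X)$ occur among the $X_j$, and $X_i\dashrightarrow X_j$ is an isomorphism for some $i<j$.

Now pull back the transforms of $D$ to a normal variety dominating $X_i,\dots,X_j$. By the negativity lemma, each flip decreases the pullback by a non-zero effective divisor. This is a contradiction.

The last assertion of the theorem is the case where $D$ is the pullback of $K_X+B$ to a small $\bQ$-factorialization.
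\end{proof}

\section{Corollaries}\label{sec:cor}

We need inversion of $F$-adjunction for a center which may have high codimension and need not be normal. The argument is that of \cite{Sch09,HX15,Das15}.

\begin{proposition}\label{prop:adjunction}
Let $(X,B)$ be a dlt pair with $\bQ$-boundary, and $f:X\to Z$ a contraction such that $-(K_X+B)$ is $f$-ample. Let $W$ be a log canonical center such that $(W^\nu,B_W)$ is globally $F$-regular over $Z$. Then $X$ is globally $F$-regular over a neighborhood of $f(W)$.
\end{proposition}

\begin{proof}
Fix $z\in f(W)$. We may assume that $Z$ is affine and that $(W^\nu,B_W)$ is globally $F$-regular.

At the generic point $\eta$ of $W$, the variety $X$ is regular and $B$ is a reduced simple normal crossing divisor with $W$ as a stratum. Choose a rational section $\omega$ of $\omega_X$ which generates $\omega_X(B)$ at $\eta$. Take $K_X$ and $K_{W^\nu}$ to be the divisors of $\omega$ and of its Poincar\'e residue. Then the support of $N=K_X+B$ does not contain $\eta$, and
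\[N|_{W^\nu}=K_{W^\nu}+B_W\]
by the definition of the different \cite[4.18]{Kol13}.

Using $\omega$ and its residue, regard the traces of Frobenius as maps $\theta:K(X)^{1/q}\to K(X)$ and $\theta_W:K(W)^{1/q}\to K(W)$. They realize the isomorphisms \eqref{eq:dual}: a section $u$ corresponds to the map $v\mapsto\theta(u^{1/q}v)$. Since traces commute with residues, $\theta$ sends $\sO_{X,\eta}^{1/q}$ to $\sO_{X,\eta}$ and induces $\theta_W$ on the residue fields.

Choose $m>0$ with $mN$ Cartier. Choose an effective ample Cartier divisor $G$ not containing $\eta$, such that $X\setminus G$ is regular and $G\geq\pm mN$. Choose an effective Cartier divisor $E$ on $W^\nu$ such that $\sO_{W^\nu}(-E)$ lies in the conductor. Write $q-1=am-r$ with $0\leq r<m$, and put $L=-amN-2G$. Then
\begin{equation}\label{eq:sandwich}
(1-q)N-3G\leq L\leq(1-q)K_X-G.
\end{equation}

By global $F$-regularity, for arbitrarily large $q$ there is a section $u$ of
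\[(1-q)K_{W^\nu}-\lceil(q-1)B_W\rceil-3G|_{W^\nu}-E\]
with $\theta_W(u^{1/q})=1$. By the first inequality in \eqref{eq:sandwich}, $u$ is a section of $L|_{W^\nu}-E$, so it lies in $H^0(W,\sO_W(L))$. As $-N$ is ample, Serre vanishing lifts it to $\widetilde u\in H^0(X,\sO_X(L))$ when $q$ is large.

By the second inequality, $v\mapsto\theta(\widetilde u^{1/q}v)$ is a map $\sO_X(G)^{1/q}\to\sO_X$. The image of $1$ lies in $H^0(X,\sO_X)=H^0(Z,\sO_Z)$ and restricts to $1$ on $W$, so it is invertible at $z$. After shrinking $Z$, the inclusion $\sO_X\to\sO_X(G)^{1/q}$ therefore splits. Moreover $X\setminus G$ is regular and affine, hence globally $F$-regular. By \cite[Theorem 3.9]{SS10}, these two facts imply that $X$ is globally $F$-regular.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dlt}]
By Proposition \ref{prop:adjunction}, it suffices to show that $(W^\nu,B_W)$ is globally $F$-regular over $Z$. This is clear if $W$ is a point. It also holds if $W$ is a curve which is finite over $Z$, because a klt pair on a regular affine curve is globally $F$-regular.

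Suppose that $W$ is a curve contracted by $f$, and put $k'=H^0(W^\nu,\sO_{W^\nu})$. Then $W^\nu$ is a smooth conic over $k'$ by \cite[Lemma 4.4]{DW22}. The divisor $B_W$ has degree less than $2$ and its non-zero coefficients are at least $1/2$, so its support has degree at most $3<p$. After a finite separable extension of $k'$, the pair thus becomes a log Fano pair on $\mathbb P^1$ with standard coefficients at rational points. For $p>5$ such a pair is globally $F$-regular, and this property descends along finite separable extensions \cite[Lemmas 5.6 and 5.7]{DW22}.

Suppose finally that $\dim W=\dim f(W)=2$. Then the Stein factorization of $W^\nu\to Z$ is birational. By \cite[Theorem 5.1]{DW22}, for $p>5$ a klt surface pair with standard coefficients is globally $F$-regular over the target of any proper birational morphism for which its anti-log canonical divisor is relatively nef. This applies to $(W^\nu,B_W)$.
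\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mds}]
By Lemma \ref{lem:bpf}, numerically trivial line bundles on $X$ are torsion, so $\operatorname{Pic}(X)_\bQ=N^1(X)_\bQ$. Let $D_1,\dots,D_\rho$ be Cartier divisors which form a basis of this space. The Cox ring $\bigoplus_{m\in\mathbb Z^\rho}H^0(X,\sO_X(D_m))$ is a quotient of $R(X;D_1,-D_1,\dots,D_\rho,-D_\rho)$, so it is finitely generated by Theorem \ref{thm:fg}. These two properties characterize Mori dream spaces among $\bQ$-factorial projective varieties \cite{HK00}.
\end{proof}

\begin{thebibliography}{BMP23}

\bibitem[AL03]{AL03} I. M. Aberbach and G. J. Leuschke, \emph{The $F$-signature and strong $F$-regularity}, Math. Res. Lett. 10 (2003).

\bibitem[AP22]{AP22} I. M. Aberbach and T. Polstra, \emph{Local cohomology bounds and the weak implies strong conjecture in dimension four}, J. Algebra 605 (2022).

\bibitem[BMP23]{BMP23} B. Bhatt, L. Ma, Z. Patakfalvi, K. Schwede, K. Tucker, J. Waldron and J. Witaszek, \emph{Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic}, Publ. Math. IH\'ES 138 (2023).

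\bibitem[Bir16]{Bir16} C. Birkar, \emph{Existence of flips and minimal models for 3-folds in char $p$}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).

\bibitem[BW17]{BW17} C. Birkar and J. Waldron, \emph{Existence of Mori fibre spaces for 3-folds in char $p$}, Adv. Math. 313 (2017).

\bibitem[CR22]{CR22} J. Carvajal-Rojas, \emph{Finite torsors over strongly $F$-regular singularities}, \'Epijournal G\'eom. Alg\'ebrique 6 (2022).

\bibitem[CTW18]{CTW18} P. Cascini, H. Tanaka and J. Witaszek, \emph{Klt del Pezzo surfaces which are not globally $F$-split}, Int. Math. Res. Not. (2018).

\bibitem[CTX15]{CTX15} P. Cascini, H. Tanaka and C. Xu, \emph{On base point freeness in positive characteristic}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

\bibitem[CL13]{CL13} A. Corti and V. Lazi\'c, \emph{New outlook on the minimal model program, II}, Math. Ann. 356 (2013).

\bibitem[Das15]{Das15} O. Das, \emph{On strongly $F$-regular inversion of adjunction}, J. Algebra 434 (2015).

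\bibitem[DW22]{DW22} O. Das and J. Waldron, \emph{On the log minimal model program for threefolds over imperfect fields of characteristic $p>5$}, J. Lond. Math. Soc. 106 (2022); arXiv:1911.04394.

\bibitem[dJ96]{dJ96} A. J. de Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES 83 (1996).

\bibitem[HW22]{HW22} C. Hacon and J. Witaszek, \emph{The minimal model program for threefolds in characteristic 5}, Duke Math. J. 171 (2022).

\bibitem[HW23]{HW23} C. Hacon and J. Witaszek, \emph{On the relative minimal model program for fourfolds in positive and mixed characteristic}, Forum Math. Pi 11 (2023).

\bibitem[HX15]{HX15} C. Hacon and C. Xu, \emph{On the three dimensional minimal model program in positive characteristic}, J. Amer. Math. Soc. 28 (2015).

\bibitem[Has03]{Has03} M. Hashimoto, \emph{Surjectivity of multiplication and $F$-regularity of multigraded rings}, Contemp. Math. 331 (2003).

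\bibitem[HH90]{HH90} M. Hochster and C. Huneke, \emph{Tight closure, invariant theory, and the Brian\c con--Skoda theorem}, J. Amer. Math. Soc. 3 (1990).

\bibitem[HK00]{HK00} Y. Hu and S. Keel, \emph{Mori dream spaces and GIT}, Michigan Math. J. 48 (2000).

\bibitem[JLR25]{JLR25} E. Jovinelly, B. Lehmann and E. Riedl, \emph{Optimal bounds in Bend-and-Break}, arXiv:2509.08065.

\bibitem[JLR26]{JLR26} E. Jovinelly, B. Lehmann and E. Riedl, \emph{Globally $F$-regular varieties are rationally chain connected}, arXiv:2611.25068.

\bibitem[Kol13]{Kol13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013.

\bibitem[KM98]{KM98} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[Kun76]{Kun76} E. Kunz, \emph{On Noetherian rings of characteristic $p$}, Amer. J. Math. 98 (1976).

\bibitem[Oka16]{Oka16} S. Okawa, \emph{On images of Mori dream spaces}, Math. Ann. 364 (2016).

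\bibitem[PT18]{PT18} T. Polstra and K. Tucker, \emph{$F$-signature and Hilbert--Kunz multiplicity: a combined approach and comparison}, Algebra Number Theory 12 (2018).

\bibitem[Sch09]{Sch09} K. Schwede, \emph{$F$-adjunction}, Algebra Number Theory 3 (2009).

\bibitem[SS10]{SS10} K. Schwede and K. E. Smith, \emph{Globally $F$-regular and log Fano varieties}, Adv. Math. 224 (2010).

\bibitem[Tan18]{Tan18} H. Tanaka, \emph{Behavior of canonical divisors under purely inseparable base changes}, J. Reine Angew. Math. 744 (2018).

\bibitem[Tuc12]{Tuc12} K. Tucker, \emph{$F$-signature exists}, Invent. Math. 190 (2012).

\bibitem[Wal23]{Wal23} J. Waldron, \emph{Mori fibre spaces for 3-folds over imperfect fields}, arXiv:2303.00615.

\bibitem[Wal26]{Wal26} J. Waldron, \emph{The cone theorem for effective fourfold pairs in characteristic $p>5$}, arXiv:2608.14236.

\end{thebibliography}

\end{document}
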